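\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ao}{A^{\circ}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inte}{int}
\allowdisplaybreaks[1]

\title{Stable double bubbles and clusters in $\R^n$ and $\Sp^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stable double bubble in $\R^n$ or $\Sp^n$ is either standard or a pair of round spheres. More generally, a stable cluster of at most $n+1$ bubbles has connected regions and spherical walls, and it is standard if it is strictly stable. Neither symmetry nor area minimization is assumed.
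\end{abstract}

\maketitle

\section{Introduction}

\subsection{The stable double bubble problem}

We extend the double bubble theorem \cite{HMRR,Rei} from clusters of least area to all clusters that are in stable equilibrium. Throughout, $n\ge 2$. Clusters are assumed to have the partial regularity that is known for minimizers (Definition~\ref{d:cluster}), and their regions are allowed to be disconnected.

\begin{theorem}\label{t:double}
A stable double bubble in $\R^n$ or $\Sp^n$ is either a standard double bubble, or the union of two round spheres that are disjoint or tangent.
\end{theorem}

Both alternatives occur. Two round spheres never have least area, since one of them can be slid until it touches the other, and a minimizer has no such singularity. So Theorem~\ref{t:double} contains the main theorem of \cite{Rei}.

In 2000, Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR} proved that the standard double bubble has least area in $\R^3$. Reichardt, Heilmann, Lai and Spielman \cite{RHLS} treated $\R^4$, and Reichardt \cite{Rei} treated $\R^n$. These proofs exhibit an instability, but they begin from the rotational symmetry of a minimizer. The conjecture that the standard double bubble is also the only stable one, apart from separate spheres, dates from the same period. In 2002, Morgan and Wichiramala \cite{MW} proved it in $\R^2$.

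In 2022, Milman and Neeman \cite{MN} reduced the symmetry needed to a single reflection. They showed that a stable cluster in $\R^n$ or $\Sp^n$ has spherical walls, provided that one reflection preserves each of its regions. For at most $n$ bubbles, they deduced that minimizers have connected regions and a Voronoi structure. In 2025, Milman and Xu \cite{MX} proved that standard clusters, and some nonstandard ones, are stable.

In 2026, Wang \cite{W1} proved Sullivan's conjecture \cite{SM} that standard clusters are the least-area clusters, for at most $n$ bubbles. Wang \cite{W2}, Lu, Wang, Xia and Zhang \cite{LWXZ}, and Xu \cite{Xu} then proved it in its whole range, at most $n+1$ bubbles. These theorems concern global minimizers. To our knowledge, it has remained open whether there is a nonstandard stable double bubble in $\R^3$ with a triple junction and no mirror symmetry.

Here, we remove the symmetry hypothesis in the whole range of Sullivan's conjecture. We count the exterior as a region, so a cluster of $q-1$ bubbles has $q$ regions. Let $\cP$ be the space of functions $\frac b2|x|^2+v\cdot x+c$ on $\R^n$, or of functions $v\cdot x+b$ on $\Sp^n$.

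\begin{theorem}\label{t:structure}
Let $R_1,\dots,R_q$ be the regions of a stable cluster in $\R^n$ or $\Sp^n$, with $q\le n+2$. Then every $R_i$ is connected, and there are $Y_1,\dots,Y_q\in\cP$ such that
\begin{equation}\label{e:voronoi}
R_i=\{x : Y_i(x)<Y_j(x)\text{ for all }j\ne i\}.
\end{equation}
In particular, the wall between two regions lies in a single round sphere or hyperplane. If every two regions share a wall, then the cluster is standard.
\end{theorem}

This covers all stable clusters of up to four bubbles in $\R^3$. A stable cluster need not be standard, as separate spheres show. However, every exception is degenerate. Call a stable cluster \emph{strictly stable} if its only volume-preserving variations with zero second variation come from isometries (Definition~\ref{d:stable}).

\begin{theorem}\label{t:strict}
A strictly stable cluster in $\R^n$ or $\Sp^n$ with $q\le n+2$ regions is standard.
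\end{theorem}

Behind these results is a bound on the Morse index, which holds for any number of regions.

\begin{theorem}\label{t:index}
If a stationary cluster in $\R^n$ or $\Sp^n$ has a wall that is not totally umbilic, then its Morse index, without volume constraints, is at least $n+2$.
\end{theorem}

For a minimal hypersurface of $\Sp^n$ this is the bound of Urbano \cite{Urb} and El Soufi \cite{ElS}. The minimal Clifford hypersurfaces attain it, so it is sharp on the sphere. We do not know whether Theorem~\ref{t:structure} holds for $q=n+3$, and our argument does not apply to hyperbolic space.

\subsection{The instability argument}

Consider first a double bubble in $\R^n$, $n\ge3$. Choose a nonconstant affine function $\varphi$ that vanishes at the centroids of the three walls. Push the boundary of one region outward with speed $\varphi$, and leave the remaining wall alone. This preserves the volumes to first order. Its second variation contains an uncontrolled integral along the triple junction, but these integrals cancel when we add over the three regions. The sum is negative unless all walls are spherical.

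With more regions there are too many centroids for one hyperplane. We therefore let $\varphi$ take values in $\R^D$, and attach to the regions anticommuting $D\times D$ matrices $\gamma_i$. We move the wall between $R_i$ and $R_j$ with the vector of speeds $(\gamma_i-\gamma_j)\varphi$. The junction integrals still cancel, but now there are only $D(q-1)$ volume constraints. One further matrix $\gamma_0$ lets us add a conformal motion, which brings the number of parameters to $D(n+2)$. On this whole family the second variation is minus a sum of squares (Proposition~\ref{p:square}). Counting dimensions shows that the walls are spherical when $q\le n+2$. The same count, with extra matrices attached to the components of a disconnected region, is used to prove connectedness.

Several ingredients come from earlier work. For one bubble in $\R^n$, the family contains the test function of Barbosa and do Carmo \cite{BdC}. The cancellation of the junction integrals, the use of affine and conformal fields together, and the identity \eqref{e:isotropy} are due to Milman and Neeman \cite{MN}, who use their reflection to satisfy the volume constraints. Section~\ref{s:cells} adapts their use of convexity and of variations that fold along an equator. What is new is the anticommuting family and the resulting dimension count.

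\section{Spheres and quadratic functions}\label{s:spheres}

Let $M$ be $\R^n$ or $\Sp^n$, with curvature $\kappa=0$ or $1$ respectively, and put $m=n-1$. The space $\cP$ has dimension $n+2$. Write $b(u)$ for the coefficient $b$ of $u\in\cP$. Then
\[
\Hess u=(b(u)-\kappa u)I .
\]
For any $x\in M$, the map $u\mapsto(u(x),\nabla u(x),b(u))$ is an isomorphism. The expression
\[
[u,u']=\langle\nabla u,\nabla u'\rangle+\kappa uu'-b(u)u'-b(u')u
\]
is constant on $M$. Indeed, $[u,u]$ equals $|v|^2-2bc$ on $\R^n$ and $|v|^2-b^2$ on $\Sp^n$. It is a Lorentzian form, invariant under the isometries of $M$, and $[u,1]=-b(u)$. If $[u,u]>0$, then $u$ changes sign across a sphere. Otherwise $u$ does not change sign, and it has at most one zero unless $u=0$. From now on, hyperplanes count as spheres.

Let $\hat M$ be $\R^n\cup\{\infty\}$ or $\Sp^n$. The null vector $P_x(y)=-\frac12|x-y|^2$ satisfies $[P_x,u]=u(x)$. Put $P_\infty=-1$, and $u(\infty)=[P_\infty,u]$. This identifies $\hat M$ conformally with the set of rays in one half $\cN$ of the null cone.

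Consider a hypersurface with unit normal $N$, second fundamental form $A=\nabla N$, and constant mean curvature $k=\frac1m\operatorname{tr}A$. Let $\Ao=A-kI$, and let
\[
L=\Delta+|A|^2+m\kappa
\]
be its Jacobi operator. Write $u_N=\langle\nabla u,N\rangle$. At a point $x$ of the hypersurface, define $Y\in\cP$ by $Y(x)=0$, $\nabla Y(x)=N$ and $b(Y)=k$. Then $[Y,Y]=1$, and
\begin{equation}\label{e:psi}
\psi_u:=u_N-ku=[Y,u]\qquad(u\in\cP).
\end{equation}

\begin{lemma}\label{l:jacobi}
For $u\in\cP$,
\[
Lu=|\Ao|^2u+m\big(b(u)-k\psi_u\big),\qquad L(u_N)=m\big(k\,b(u)+\kappa\psi_u\big).
\]
If $\Ao=0$ on a connected hypersurface, then $Y$ is constant along it and the hypersurface lies in the sphere $\{Y=0\}$. Any $u\in\cP$ that vanishes on it is a multiple of $Y$.
\end{lemma}

\begin{proof}
Let $\sigma=b(u)-\kappa u$. The Hessian of $u$ on the hypersurface is $\sigma I-u_NA$, and its trace gives the first formula. The gradient of $u_N$ is $A\nabla^\top u$, and $\dv A=0$ by the Codazzi equation. Hence $\Delta u_N=mk\sigma-|A|^2u_N$, which is the second formula.

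The gradient of $\psi_u$ is $\Ao\nabla^\top u$, so $\Ao=0$ makes $Y$ constant by \eqref{e:psi}. If $u$ vanishes on the hypersurface, then at any of its points $\nabla u=\mu N$ and $b(u)=\mu k$ for some $\mu$. Thus $u=\mu Y$.
\end{proof}

The next lemma straightens all the spheres orthogonal to a given $\eta\in\cP$.

\begin{lemma}\label{l:cone}
Suppose that $U=\{x\in\hat M:\eta(x)>0\}$ is nonempty. The projection $\cP\to\cP/\R\eta\cong\R^{n+1}$ maps the rays of $\cN$ over $U$ diffeomorphically onto an open cone $\Gamma$. The elements of $\eta^\perp$ are the linear functions on $\cP/\R\eta$. Moreover:
\begin{enumerate}
\item If $[\eta,\eta]<0$, then $U=\hat M$ and $\Gamma=\R^{n+1}\smallsetminus\{0\}$.
\item If $[\eta,\eta]=0$, then $U$ omits one point and $\Gamma$ is a half-space.
\item If $[\eta,\eta]>0$, then $\Gamma$ is a round convex cone. The map extends to a homeomorphism taking the rays over the sphere $\{\eta=0\}$ to the rays of $\partial\Gamma$.
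\end{enumerate}
\end{lemma}

\begin{proof}
A root of the polynomial $t\mapsto[p+t\eta,p+t\eta]$ satisfies $[p+t\eta,\eta]>0$ exactly when the derivative there is positive. There is at most one such root, and it is simple. Such a root exists, and gives a point of $\cN$, under the following conditions in the three cases: $p\notin\R\eta$; $[p,\eta]>0$; the projection of $p$ to $\eta^\perp$ lies strictly inside $\cN$. In the last case the root is double when that projection lies on $\cN$, which gives the extension.
\end{proof}

A \emph{standard cluster} is the image, under a conformal map $\Sp^n\to\hat M$, of the partition of $\Sp^n$ into the Voronoi cells of the vertices of a centered regular simplex. In $\R^n$, the point $\infty$ must lie inside a region.

\begin{lemma}\label{l:standard}
A cluster of the form \eqref{e:voronoi} with $[Y_i-Y_j,Y_i-Y_j]=1$ for all $i\neq j$ is standard, and the differences $Y_i-Y_j$ span a positive definite subspace of $\cP$.
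\end{lemma}

\begin{proof}
Subtract the average of the $Y_i$. They then have the Gram matrix of a centered regular simplex, so their span is positive definite and is orthogonal to some $\eta$ with $[\eta,\eta]<0$. Identify $\hat M$ conformally with the unit sphere of $\eta^\perp$. Then \eqref{e:voronoi} describes the Voronoi cells of the points $-Y_i$.
\end{proof}

\section{Stable clusters}\label{s:clusters}

\begin{definition}\label{d:cluster}
A \emph{cluster} consists of $q\ge2$ disjoint nonempty open \emph{regions} $R_1,\dots,R_q\subset M$. The complement $\Sigma$ of their union is compact, and is a disjoint union $\Sigma^1\cup\Sigma^2\cup\Sigma^s$ with the following properties.
\begin{enumerate}
\item Near a point of $\Sigma^1$, $\Sigma$ is a smooth hypersurface separating two different regions. The set $\Sigma^1$ is dense in $\Sigma$.
\item Near a point of $\Sigma^2$, a smooth diffeomorphism takes $\Sigma$ to the product of $\R^{n-2}$ with three rays in the plane, and $\Sigma^2$ to the spine.
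\item The set $\Sigma^s$ is closed, and is a countable union of compact sets of finite $\cH^{n-3}$ measure. It is empty if $n=2$.
\item There is a constant $C$ with $\cH^{n-1}(\Sigma\cap B_r(x))\le Cr^{n-1}$ for all $x$ and $r$.
\end{enumerate}
A \emph{double bubble} is a cluster with $q=3$. A \emph{cell} is a connected component of a region.
\end{definition}

Area-minimizing clusters have these properties; see \cite[Section~2]{MN}, which collects the results of Almgren, Taylor and others. We do not assume that there are finitely many cells, or that the curvature is integrable near $\Sigma^s$. In $\R^n$ we assign $\infty$ to the unbounded cell.

The \emph{wall} $\Sigma_{ij}$ is the part of $\Sigma^1$ between $R_i$ and $R_j$. Its normal $N_{ij}$ points from $R_i$ into $R_j$. The two regions are \emph{adjacent} if $\Sigma_{ij}\neq\emptyset$. The adjacency graph is connected, because the closed $\cH^{n-1}$-null set $\Sigma^2\cup\Sigma^s$ does not separate $M$. An unmarked integral is taken over $\Sigma^1$, with each wall counted once.

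A cluster is \emph{stationary} if its walls meet at $120$ degrees along $\Sigma^2$, and there are constants $k_i$ such that $\Sigma_{ij}$ has mean curvature $k_{ij}=k_i-k_j$ with respect to $N_{ij}$. At a junction of $R_i,R_j,R_l$, write $\sum_{\rm cyc}$ for the sum over $ij,jl,li$. The outward conormal of $\Sigma_{ij}$ is
\begin{equation}\label{e:conormal}
\nu_{ij}=(N_{jl}-N_{li})/\sqrt3 .
\end{equation}
Put
\begin{equation}\label{e:rho}
a_{ij}=A_{ij}(\nu_{ij},\nu_{ij}),\qquad \rho_{ij}=(a_{jl}-a_{li})/\sqrt3 .
\end{equation}
The cyclic sums of $N$, $\nu$, $k$ and $\rho$ vanish.

A \emph{variation} is a family of normal speeds $f_{ij}=-f_{ji}$ on the walls, locally Lipschitz up to $\Sigma^2$, with $\sum_{\rm cyc}f_{ij}=0$ on $\Sigma^2$. It is a \emph{test variation} if it vanishes near $\Sigma^s$. The first variation of the volumes and the second variation form are
\begin{align*}
\delta V_i(f)&=\sum_{j\ne i}\int_{\Sigma_{ij}}f_{ij},\\
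Q(f)&=\int\Big(|\nabla f|^2-(|A|^2+m\kappa)f^2\Big)-\int_{\Sigma^2}\sum_{\rm cyc}\rho_{ij}f_{ij}^2 ;
\end{align*}
see \cite[Section~3]{HMRR} and \cite{MN}. By connectedness of the adjacency graph, $\delta V$ maps the test variations onto the $(q-1)$-dimensional space of vectors with sum zero.

\begin{definition}\label{d:stable}
A stationary cluster is \emph{stable} if $Q(f)\ge0$ for all test variations with $\delta V(f)=0$. A variation is \emph{neutral} if it is the $L^2$ limit of test variations $f_t$ with $\delta V(f_t)=0$ and $Q(f_t)\to0$. A stable cluster is \emph{strictly stable} if every neutral variation is the normal component of a Killing field. The \emph{Morse index} is the supremum of the dimensions of spaces of test variations on which $Q$ is negative definite.
\end{definition}

Smooth test variations are $H^1$-dense among Lipschitz ones, and they are normal components of smooth vector fields supported away from $\Sigma^s$. So a cluster that minimizes area among its small volume-preserving deformations is stable.

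The bilinear form $Q(f,g)$ makes sense as soon as $g$ is a test variation. If $f$ is smooth up to $\Sigma^2$, integration by parts gives
\begin{equation}\label{e:green}
Q(f,g)=-\int g\,Lf+\int_{\Sigma^2}\sum_{\rm cyc}g_{ij}\,(\partial_\nu-\rho_{ij})f_{ij}.
\end{equation}
If $\zeta$ is Lipschitz on $M$ and vanishes near $\Sigma^s$, the product rule gives, for any two variations,
\begin{equation}\label{e:local}
Q(\zeta f,\zeta g)=Q(f,\zeta^2g)+\int\Big(|\nabla\zeta|^2fg+\zeta\langle\nabla\zeta,f\nabla g-g\nabla f\rangle\Big).
\end{equation}

\begin{lemma}\label{l:cutoff}
There are Lipschitz functions $\zeta_t\colon M\to[0,1]$, $t=1,2,\dots$, that vanish near $\Sigma^s$, equal $1$ at distance more than $1/t$ from $\Sigma^s$, and satisfy $\int|\nabla\zeta_t|^2\to0$.
\end{lemma}

\begin{proof}
This is the usual capacity argument. Let $K$ be compact with $\cH^{n-3}(K)<\infty$. Cover it by finitely many arbitrarily small balls, whose radii satisfy $\sum r^{n-3}\le C_K$. For each ball take a $1/r$-Lipschitz function that is $0$ on the ball and $1$ outside its double. By the area bound, the minimum of these functions has energy at most a constant $C_K'$.

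Repeat this $J$ times, each time inside a neighborhood of $K$ on which the previous function vanishes. The gradients live on disjoint sets, so the average has energy at most $C'_K/J$. Do this for the $j$th compact piece of $\Sigma^s$, making the energy less than $2^{-j}/t$. Finitely many of the neighborhoods on which these functions vanish cover $\Sigma^s$, and we take the minimum of the corresponding functions.
\end{proof}

We record two integral identities. For a smooth vector field $X$ on $M$, apply the divergence theorem on the walls to $\zeta_tX$. The junction terms cancel, and in the limit
\begin{equation}\label{e:first}
\int\dv_\Sigma X=m\int k\langle X,N\rangle .
\end{equation}
Next, each region has finite perimeter and compact boundary. So by the Gauss--Green theorem,
\begin{equation}\label{e:flux}
\sum_{j\neq i}\int_{\Sigma_{ij}}\langle X,N_{ij}\rangle=0\qquad\text{if }\dv X=0 .
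\end{equation}
For the unbounded region, \eqref{e:flux} follows by adding the identities for the other regions.

\section{Affine and conformal variations}\label{s:scalar}

In this section and the next, the cluster is stationary and $q$ is arbitrary.

\begin{lemma}\label{l:robin}
For $w\in\cP$, the variation $z=w_N$ satisfies $Q(z,g)=-\int g\,Lz$ for every test variation $g$.
\end{lemma}

\begin{proof}
By \eqref{e:green}, it suffices to show that $(\partial_\nu-\rho)z$ has the same value on the three walls at a junction. Number them $1,2,3$ in cyclic order, and let $\tau$ be the component of $\nabla w$ tangent to $\Sigma^2$. By \eqref{e:conormal} and \eqref{e:rho},
\[
(\partial_\nu-\rho_1)z_1=A_1(\tau,\nu_1)+\frac{a_1(z_2-z_3)-(a_2-a_3)z_1}{\sqrt3}.
\]
The term $A_1(\tau,\nu_1)=\langle\nabla_\tau N_1,\nu_1\rangle$ is the same for the three walls, since their frames $(N,\nu)$ differ by constant rotations.

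The cyclic sum of $A(e,e)$ vanishes for $e$ tangent to $\Sigma^2$, because $\sum_{\rm cyc}N=0$. As $\sum_{\rm cyc}k=0$, it follows that $a_1+a_2+a_3=0$. Also $z_1+z_2+z_3=0$. Hence the numerator above equals $2(a_1z_2-a_2z_1)$, which is invariant under cyclic permutation.
\end{proof}

Define an $(n+2)$-dimensional space $\cG$ of pairs $(\varphi,w)\in\cP\times\cP$ as follows.
\begin{itemize}
\item On $\Sp^n$, $\varphi$ is arbitrary and $w=\varphi$.
\item On $\R^n$, $\varphi$ is affine and $w$ is a multiple of $|x|^2$.
\end{itemize}
For such a pair write $b=b(w)$, $\psi=\psi_\varphi$ and $z=w_N$. In both cases $\kappa w=\kappa\varphi$ and $b(\varphi)=\kappa b$. So Lemma~\ref{l:jacobi} reads
\begin{equation}\label{e:L}
L\varphi=|\Ao|^2\varphi+m(\kappa b-k\psi),\qquad Lz=m(kb+\kappa\psi).
\end{equation}

\begin{lemma}\label{l:scalar}
For $(\varphi,w)\in\cG$,
\[
\int\big(\kappa b\varphi-k\varphi\psi+kbz+\kappa z\psi\big)=\int(\psi^2+b^2).
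\]
\end{lemma}

\begin{proof}
Taking $X=\nabla w$ in \eqref{e:first} gives
\begin{equation}\label{e:minkowski}
\int kz=\int(b-\kappa\varphi).
\end{equation}
So the first and third terms contribute $\int b^2$. On $\Sp^n$ we have $z=\varphi_N$, and the other two terms add up to $\psi^2$.

On $\R^n$ it remains to prove that
\begin{equation}\label{e:isotropy}
\int\varphi_N\psi=0 .
\end{equation}
Let $v=\nabla\varphi$. The field $n\varphi v-|v|^2x$ is divergence free. Multiply \eqref{e:flux} by $k_i$, sum over $i$, and use \eqref{e:minkowski} with $w=|x|^2/2$. This gives
\[
n\int k\varphi\varphi_N=|v|^2\int k\langle x,N\rangle=\int|v|^2 .
\]
Taking $X=\varphi v$ in \eqref{e:first} gives $\int(|v|^2-\varphi_N^2)=m\int k\varphi\varphi_N$. Subtracting, we find $\int\varphi_N^2=\int k\varphi\varphi_N$, which is \eqref{e:isotropy}.
\end{proof}

\section{Instability by anticommuting variations}\label{s:clifford}

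A \emph{refinement} of the cluster is a cluster with the same $\Sigma$ and finitely many regions, each contained in one of the $R_i$. The cluster is a refinement of itself. A refinement is stationary, and has the same variations and the same form $Q$. Fix a refinement with $p$ regions. In this section the indices $i,j$ refer to it.

Let $D=2^p$. Choose real symmetric $D\times D$ matrices $\gamma_0,\gamma_1,\dots,\gamma_p$ that anticommute pairwise, with $\gamma_0^2=I$ and $\gamma_i^2=\frac12I$ for $i\ge1$. For example, take
\[
\gamma_0=\sigma_3^{\otimes p},\qquad \gamma_i=\tfrac1{\sqrt2}\,\sigma_3^{\otimes(i-1)}\otimes\sigma_1\otimes I^{\otimes(p-i)},
\]
where $\sigma_1,\sigma_3$ are the real Pauli matrices. Put
\[
\gamma_{ij}=\gamma_i-\gamma_j,\qquad K_i=\gamma_i\gamma_0,\qquad K_{ij}=K_i-K_j .
\]
For $i\neq j$, the matrix $\gamma_{ij}$ is symmetric and orthogonal, and $K_{ij}$ is skew-symmetric and orthogonal.

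An element $(\Phi,W)$ of $\cG^D$ is a pair of $\R^D$-valued functions. Write $b=b(W)\in\R^D$ and $\Psi=\Phi_N-k\Phi$. Define the $\R^D$-valued variation
\begin{equation}\label{e:F}
F=\gamma_{ij}\Phi+\gamma_0W_N\qquad\text{on }\Sigma_{ij}.
\end{equation}
Each component of $F$ is a variation, because $\sum_{\rm cyc}\gamma_{ij}=0$ and $\sum_{\rm cyc}N_{ij}=0$. We extend $Q$ to vector-valued variations by adding over the components.

\begin{proposition}\label{p:square}
As $t\to\infty$, uniformly for $(\Phi,W)$ in bounded subsets of $\cG^D$,
\[
Q(\zeta_tF)\le-\frac12\int\zeta_t^2|\Ao|^2|\Phi|^2-m\int|\Psi-K_{ij}b|^2+o(1).
\]
\end{proposition}

If $\Sigma^s$ is empty, the proof gives the identity
\[
Q(F)=-\int|\Ao|^2|\Phi|^2-m\int|\Psi-K_{ij}b|^2 .
\]

\begin{proof}
Write $g=\gamma_{ij}\Phi$, $h=\gamma_0W_N$ and $\zeta=\zeta_t$. Since $\gamma_{ij}$ is orthogonal, the junction term in \eqref{e:green} for $Q(g,\zeta^2g)$ is
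\[
\zeta^2\sum_{\rm cyc}\Big(\langle\Phi,\partial_{\nu_{ij}}\Phi\rangle-\rho_{ij}|\Phi|^2\Big)=0 .
\]
By Lemma~\ref{l:robin}, there are no junction terms in $Q(h,\zeta^2h)$ or $Q(h,\zeta^2g)$. So \eqref{e:local} gives
\begin{equation}\label{e:expand}
Q(\zeta F)=-\int\zeta^2\Big(\langle\Phi,L\Phi\rangle+\langle W_N,LW_N\rangle+2\langle g,Lh\rangle\Big)+\mathcal E .
\end{equation}
The functions $g$, $h$ and $\nabla g$ are bounded, while $|g|=|\Phi|$ and $|\nabla h|\le C(1+|\Ao|)$. Therefore
\[
|\mathcal E|\le C\int\Big(|\nabla\zeta|^2+|\nabla\zeta|+\zeta|\nabla\zeta||\Ao||\Phi|\Big)\le\frac12\int\zeta^2|\Ao|^2|\Phi|^2+o(1).
\]

By \eqref{e:L}, the bracket in \eqref{e:expand} is $|\Ao|^2|\Phi|^2$ plus bounded terms. In the bounded terms we may replace $\zeta^2$ by $1$, at a cost of $o(1)$. By Lemma~\ref{l:scalar}, applied to each component, the bounded terms from the first two products integrate to $m\int(|\Psi|^2+|b|^2)$.

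For the cross term, \eqref{e:L} gives $\langle g,Lh\rangle=m\langle\Phi,K_{ij}(kb+\kappa\Psi)\rangle$. Put $\sigma=b-\kappa\Phi$. Since $K_{ij}$ is skew-symmetric,
\begin{equation}\label{e:cross}
\langle\Phi,K_{ij}(kb+\kappa\Psi)\rangle=\langle\Phi_N,K_{ij}\sigma\rangle-\langle\Psi,K_{ij}b\rangle .
\end{equation}
Let $X_i$ be the vector field on $M$ dual to the one-form $\langle d\Phi,K_i\sigma\rangle$. We have $\Hess\Phi=\kappa\sigma I$ and $d\sigma=-\kappa\,d\Phi$. In an orthonormal frame $(e_s)$ it follows that
\[
\dv X_i=n\kappa\langle\sigma,K_i\sigma\rangle-\kappa\sum_s\langle\partial_{e_s}\Phi,K_i\partial_{e_s}\Phi\rangle=0 .
\]
The integral $\int\langle\Phi_N,K_{ij}\sigma\rangle$ is the sum over $i$ of the flux of $X_i$ out of the $i$th region. It vanishes by \eqref{e:flux}. So \eqref{e:cross} gives $\int\langle g,Lh\rangle=-m\int\langle\Psi,K_{ij}b\rangle$.

Since $|K_{ij}b|=|b|$, the bounded terms add up to $m\int|\Psi-K_{ij}b|^2$.
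\end{proof}

Let $\cU$ be the subspace of $\cG^D$ defined by
\begin{equation}\label{e:U}
|\Ao|\,\Phi=0\quad\text{and}\quad\Psi=K_{ij}b\qquad\text{on every }\Sigma_{ij}.
\end{equation}

\begin{corollary}\label{c:count}
Suppose that $Q\ge0$ on a subspace $\cW$ of the test variations, of codimension at most $d\le n+1$. Then, for every refinement, $\cU$ contains a subspace $\cU'$ of dimension $D(n+2-d)$ with the following property. For each element of $\cU'$, every component of $F$ is an $L^2$ limit of variations $f_t\in\cW$ with $Q(f_t)\to0$.
\end{corollary}

\begin{proof}
Requiring all components of $\zeta_tF$ to lie in $\cW$ imposes at most $Dd$ linear conditions on $\cG^D$. Choose a subspace $\cU_t$ of dimension $D(n+2-d)$ on which they hold. Along a subsequence, $\cU_t$ converges to a subspace $\cU'$ of the same dimension.

Given an element of $\cU'$, approximate it by elements of $\cU_t$, with variations $F_t$. Each component of $\zeta_tF_t$ has $Q\ge0$. Proposition~\ref{p:square} and Fatou's lemma now give \eqref{e:U}, and also show that $Q(\zeta_tF_t)\to0$. Finally, $\zeta_tF_t\to F$ in $L^2$.
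\end{proof}

\begin{corollary}\label{c:umbilic}
Under the hypothesis of Corollary~\ref{c:count}, $\Ao=0$ on every wall.
\end{corollary}

\begin{proof}
Take a nonzero element of $\cU$. If $\Phi=0$, then \eqref{e:U} gives $b=0$, and so $W=0$. Hence some component $\varphi$ of $\Phi$ is nonzero. We have $\Ao=0$ wherever $\varphi\ne0$. An open piece of wall on which $\varphi=0$ lies in a sphere, so $\Ao=0$ there too. These two sets together are dense in $\Sigma^1$.
\end{proof}

\section{Cell classification}\label{s:cells}

Throughout this section the cluster is stable and $q\le n+2$. Corollary~\ref{c:count} applies with $d=q-1$. So the walls are umbilic, and for every refinement
\begin{equation}\label{e:dim}
\dim\cU\ge D(n+3-q)\ge D .
\end{equation}

\subsection{Potentials}

By Lemma~\ref{l:jacobi}, the vector $Y\in\cP$ is locally constant on each oriented wall. At a junction $\sum_{\rm cyc}Y=0$, since the values, the gradients and the coefficients $b$ each sum to zero.

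Thus, near any point of $M\smallsetminus\Sigma^s$, there is a locally constant function $M\smallsetminus\Sigma\to\cP$ whose jumps across the walls are the vectors $Y$. It is unique up to adding a constant vector. Since $\Sigma^s$ is closed and $\cH^{n-2}$-null, $M\smallsetminus\Sigma^s$ is simply connected, and these functions patch together. We obtain a vector $Y_\alpha\in\cP$ for each cell $\alpha$, such that
\[
Y=Y_{\alpha\beta}:=Y_\alpha-Y_\beta
\]
on any wall oriented from $\alpha$ into $\beta$. In particular $[Y_{\alpha\beta},Y_{\alpha\beta}]=1$ for adjacent cells. Near their wall, $Y_\alpha<Y_\beta$ on the side of $\alpha$.

Let $r$ be the dimension of the span of all the $Y_{\alpha\beta}$ in $\cP/\R1$. Put
\[
\Pi=\{\varphi\in\cP:\ [\varphi,1]=0\text{ and }[\varphi,Y_{\alpha\beta}]=0\text{ for all }\alpha,\beta\},\qquad\dim\Pi=n+1-r .
\]

\begin{lemma}\label{l:rank}
Fix a refinement with $p$ regions. The elements of $\cU$ with $b=0$ form a space of dimension $D\dim\Pi$. If some element of $\cU$ has $b\ne0$, then $r\ge p-1$.
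\end{lemma}

\begin{proof}
If $b=0$, then $W=\kappa\Phi$, and \eqref{e:U} says that $\Phi\in\Pi^D$. Suppose that $b\ne0$. Compose $u\mapsto[u,\Phi]\in\R^D$ with the orthogonal projection onto $b^\perp$. This map kills $1$, because $[1,\Phi]=-\kappa b$. It sends the vector $Y$ on $\Sigma_{ij}$ to $K_{ij}b$. The vectors $K_1b,\dots,K_pb$ are orthogonal and nonzero, and the adjacency graph is connected. So the images span a space of dimension $p-1$.
\end{proof}

\subsection{Convexity}

Let $\eta\in\cP$ be orthogonal to all the $Y_{\alpha\beta}$, and suppose that $U=\{\eta>0\}$ is nonempty. Use Lemma~\ref{l:cone} to regard subsets of $U$ as cones in $\Gamma\subset\R^{n+1}$. After subtracting one $Y_\alpha$ from all of them, the $Y_\alpha$ are linear functions on $\R^{n+1}$. For a cell $\alpha$ that meets $U$, let
\[
\Lambda_\alpha=\{y\in\R^{n+1}:Y_\alpha(y)\le Y_\beta(y)\text{ for all cells $\beta$ that meet }U\}.
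\]

\begin{lemma}\label{l:convex}
If distinct cells $\alpha,\beta$ both meet $U$, then $Y_\alpha<Y_\beta$ on $\alpha\cap U$. Moreover, $\alpha\cap U$ corresponds to $\Gamma\cap\inte\Lambda_\alpha$.
\end{lemma}

\begin{proof}
Fix $y\in\Gamma$ in $\alpha$. The cone over $\Sigma^2\cup\Sigma^s$, together with the origin, is $\cH^n$-null, and the walls lie in countably many hyperplanes. So for almost every $y'\in\Gamma$ in $\beta$, the segment from $y'$ to $y$ lies in $\Gamma$, avoids that cone, and crosses the walls transversally. There are finitely many crossings, and at least one.

On the segment, consider the function that equals $Y_{\alpha'}$ in each cell $\alpha'$. It is continuous and piecewise linear, and its slope strictly decreases at each crossing. It agrees with $Y_\beta$ near $y'$. Hence $Y_\alpha(y)<Y_\beta(y)$.

It follows that the open set $\alpha\cap U$ lies in $\inte\Lambda_\alpha$, and that $\Gamma\cap\inte\Lambda_\alpha$ meets no other cell. The latter set is open, so it misses $\Sigma^1$, and hence its closure $\Sigma$. It therefore lies in $\alpha$.
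\end{proof}

When $[\eta,\eta]>0$, call the sphere $\{\eta=0\}$ the \emph{equator}. By \eqref{e:psi}, $\eta_N=0$ wherever a wall meets the equator. So the walls are orthogonal to the equator, and $\Sigma^2$ is transverse to it; if $n=2$, then $\Sigma^2$ misses it. In particular, $\Sigma$ meets the equator in an $\cH^{n-1}$-null set.

\begin{lemma}\label{l:interior}
Suppose that $[\eta,\eta]>0$ and that a cell $\alpha$ is contained in $U$. Then $\inte\Lambda_\alpha\subset\Gamma$, and the vectors $Y_{\alpha\beta}$, for $\beta$ meeting $U$, span $\eta^\perp$.
\end{lemma}

\begin{proof}
Suppose that $\inte\Lambda_\alpha$ meets $\partial\Gamma$. Then an open piece of the equator has $\alpha$ on one side of it. Some point of that piece is not in $\Sigma$, and so belongs to $\alpha$, a contradiction. Since $\inte\Lambda_\alpha$ is connected, it lies in $\Gamma$. Thus $\Lambda_\alpha$ contains no line, which means that its defining linear functions span $\eta^\perp$.
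\end{proof}

\subsection{Clusters orthogonal to a hyperplane}

\begin{proposition}\label{p:orthogonal}
Suppose that $\varphi\in\Pi$ is nonzero. Then $[\varphi,\varphi]>0$, every cell meets the equator $\{\varphi=0\}$, and every region is connected.
\end{proposition}

\begin{proof}
The function $\varphi$ is linear on $\Sp^n$ and affine on $\R^n$. In $\R^n$ it is not constant, for otherwise $k=0$ on all walls, contradicting \eqref{e:minkowski}. So we may normalize $[\varphi,\varphi]=1$. Then $|\nabla\varphi|=1$ on the equator.

Let $c_\alpha$ be a bounded function of the cells. Consider the variation
\[
f_{\alpha\beta}=(c_\alpha-c_\beta)\max(\varphi,0).
\]
Since $\psi_\varphi=0$ and $b(\varphi)=0$, Lemma~\ref{l:jacobi} gives $L\varphi=0$. The walls are umbilic, so $a_{ij}=k_{ij}$. By \eqref{e:conormal} and \eqref{e:rho}, $(\partial_\nu-\rho)\varphi$ is a difference of two values of $\psi_\varphi/\sqrt3$, and so it vanishes. Integrating by parts over $\{\varphi>0\}$, we find for every test variation $g$ that
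\begin{equation}\label{e:fold}
Q(f,g)=-\int_{\Sigma^1\cap\{\varphi=0\}}(c_\alpha-c_\beta)\,g_{\alpha\beta}.
\end{equation}
In particular $Q(f,\zeta_t^2f)=0$, and so $Q(\zeta_tf)\to0$ by \eqref{e:local}. We claim that
\begin{equation}\label{e:addfold}
Q(g)+2Q(f,g)\ge0\qquad\text{whenever }\delta V(f)+\delta V(g)=0 .
\end{equation}
Indeed, choose $e_t\to0$ in a fixed finite-dimensional space of test variations, so that $g+e_t+\zeta_tf$ preserves the volumes. For large $t$, we have $\zeta_t=1$ near the supports of $g$ and $e_t$. Stability gives
\[
0\le Q(g+e_t)+2Q(f,g+e_t)+Q(\zeta_tf),
\]
and \eqref{e:addfold} follows in the limit.

\smallskip\noindent$\bullet$ \emph{Every cell meets the equator.} Suppose that $\alpha$ does not. Changing the sign of $\varphi$ if necessary, we may assume that $\varphi>0$ on $\alpha$. Let $c$ be $1$ on $\alpha$ and $0$ on all other cells. No wall of $\alpha$ meets the equator, so $Q(f,\cdot)=0$ by \eqref{e:fold}. Also $\delta V(f)\ne0$, because the region containing $\alpha$ gains volume. Apply \eqref{e:addfold} to the multiples of $f$. It shows that $Q\ge0$ on the space $\{g:\delta V(g)\in\R\,\delta V(f)\}$, which has codimension $q-2$. By Corollary~\ref{c:count}, every refinement has
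\[
\dim\cU\ge D(n+4-q)\ge2D .
\]

On the other hand, by Lemma~\ref{l:interior} the $Y_{\alpha\beta}$ span $\varphi^\perp$, which has dimension $n+1$ and contains $1$. So $r=n$, $\dim\Pi=1$, and there are at least $n+2$ cells. Take a refinement with $p=n+2$. Then Lemma~\ref{l:rank} gives $\dim\cU=D$, a contradiction.

\smallskip\noindent$\bullet$ \emph{Every region is connected.} Otherwise there is a refinement with $q+1$ regions. The functions $c$ that are constant on each of these regions form a $q$-dimensional space, modulo constants. So there is a nonconstant $c$ with $\delta V(f)=0$.

The set $\Sigma^2\cup\Sigma^s$ meets the equator in a closed $\cH^{n-2}$-null set, which does not separate the equator. Since every cell meets the equator, some point $x\in\Sigma^1$ on the equator lies between cells with $c_\alpha\ne c_\beta$. Choose $g$ supported near $x$, with $\int g_{\alpha\beta}=0$, such that $g_{\alpha\beta}$ is nonnegative on the equator and positive at $x$. Then $\delta V(g)=0$, while $Q(f,g)\ne0$ by \eqref{e:fold}. A small multiple of $g$, of the appropriate sign, violates \eqref{e:addfold}.
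\end{proof}

\subsection{The remaining clusters}

\begin{proposition}\label{p:critical}
Suppose that $\Pi=0$. Then $q=n+2$, every region is connected, and the vectors $Y_{\alpha\beta}$ span a hyperplane $\eta^\perp$. If $[\eta,\eta]>0$, then every region meets the equator $\{\eta=0\}$.
\end{proposition}

\begin{proof}
Here $r=n+1$. By \eqref{e:dim} and Lemma~\ref{l:rank}, every refinement has an element of $\cU$ with $b\neq0$, and hence has $p\le n+2$. So there are at most $n+2$ cells. Since $r=n+1$, there are exactly $n+2$ cells, and the $Y_{\alpha\beta}$ span a hyperplane $\eta^\perp$. Also $(\Phi,W)\mapsto b$ is injective on $\cU$, so $\dim\cU\le D$. Now \eqref{e:dim} forces $q=n+2$, and the cells are the regions.

Suppose that $[\eta,\eta]>0$ and that $R_1$ misses the equator, say $R_1\subset U=\{\eta>0\}$. By Lemma~\ref{l:interior}, all regions meet $U$, and $\Lambda_1$ is a simplicial cone in $\overline\Gamma$. It has one facet $\{Y_1=Y_j\}\cap\Lambda_1$ for each $j\ne1$. As $\Gamma$ is round, the relative interior of every face of dimension at least $2$ lies in $\Gamma$. By Lemma~\ref{l:convex}, the region on the other side of the $j$th facet is $R_j$.

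The face common to the $j$th and $l$th facets therefore gives points in the closures of $R_1$, $R_j$ and $R_l$. One of these points is not in $\Sigma^s$: they form a set of dimension $n-2$ if $n\ge3$, and $\Sigma^s$ is empty if $n=2$. That point lies in $\Sigma^2$, so the three regions are pairwise adjacent.

Hence $[Y_i-Y_j,Y_i-Y_j]=1$ for all $i\neq j$. The $Y_i$ form a regular simplex, so $\eta^\perp$ is positive definite. This is impossible when $[\eta,\eta]>0$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{t:index}]
Suppose that the index is $d\le n+1$. Take a negative definite subspace of dimension $d$. Its $Q$-orthogonal complement has codimension $d$, and $Q\ge0$ there. By Corollary~\ref{c:umbilic}, all walls are umbilic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
By Propositions~\ref{p:orthogonal} and~\ref{p:critical}, the regions are connected, and there is a nonzero $\eta\in\cP$ orthogonal to all $Y_i-Y_j$. Moreover, every region meets each of the sets $\{\eta>0\}$ and $\{\eta<0\}$ that is nonempty. Lemma~\ref{l:convex}, applied to $\pm\eta$, gives $Y_i<Y_j$ on $R_i\smallsetminus\{\eta=0\}$.

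So $Y_j-Y_i$ is nonnegative on the open set $R_i$, and takes both signs on $M$. It changes sign across its zero set, and is therefore positive on $R_i$. Conversely, the open set on the right of \eqref{e:voronoi} meets no other region. It thus misses $\Sigma^1$ and its closure $\Sigma$, and lies in $R_i$. This proves \eqref{e:voronoi}.

The wall $\Sigma_{ij}$ lies in the sphere $\{Y_i=Y_j\}$. If all pairs of regions are adjacent, the cluster is standard by Lemma~\ref{l:standard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:strict}]
Use the vectors $Y_i$ of Theorem~\ref{t:structure}, and write $Y_{ij}=Y_i-Y_j$. Apply Corollary~\ref{c:count} to the cluster itself, with $\cW=\ker\delta V$. We get a space $\cU'$ of dimension $D(n+3-q)$, for whose elements all components of $F$ are neutral. By hypothesis they are normal components of Killing fields. Fix $(\Phi,W)\in\cU'$.

A Killing field $X$ acts on $\cP$ by differentiation. This action is skew for $[\cdot,\cdot]$ and kills $1$, and $\langle X,N_{ij}\rangle=XY_{ij}$ on $\Sigma_{ij}$. Hence $F=T_0Y_{ij}$ on $\Sigma_{ij}$, for a linear map $T_0\colon\cP\to\cP^D$ with $[T_0u,u]=0$ and $T_01=0$. By \eqref{e:psi}, $W_N=[W,Y_{ij}]-[1,Y_{ij}]W$ on $\Sigma_{ij}$. Put
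\[
Tu=T_0u-\gamma_0\big([W,u]\,1-[1,u]\,W\big).
\]
Then $[Tu,u]=0$ and $T1=\gamma_0(b-\kappa W)$. By \eqref{e:F}, $\gamma_{ij}\Phi=TY_{ij}$ on $\Sigma_{ij}$.

For adjacent regions, Lemma~\ref{l:jacobi} now gives $\gamma_{ij}\Phi=TY_{ij}+\mu_{ij}Y_{ij}$ in $\cP^D$, with $\mu_{ij}\in\R^D$. Pair this with $Y_{ij}$, using $[\Phi,Y_{ij}]=K_{ij}b$. We find $\mu_{ij}=\gamma_{ij}K_{ij}b=\gamma_0b$. Adding along paths in the adjacency graph, we obtain for \emph{all} $i\ne j$
\begin{equation}\label{e:allpairs}
\gamma_{ij}\Phi=TY_{ij}+(\gamma_0b)\,Y_{ij},\qquad[\Phi,Y_{ij}]=K_{ij}b .
\end{equation}
Pairing with $Y_{ij}$ once more gives $\gamma_0b=[Y_{ij},Y_{ij}]\,\gamma_0b$. If some element of $\cU'$ has $b\ne0$, the cluster is therefore standard, by Lemma~\ref{l:standard}.

Suppose instead that $b=0$ throughout $\cU'$. By Lemma~\ref{l:rank}, $\dim\Pi\ge n+3-q$, that is, $r\le q-2$. So there are numbers $c_i$, not all zero and with sum zero, such that $\sum c_iY_i$ is a constant $s$. Now $W=\kappa\Phi$, and \eqref{e:allpairs} gives
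\[
\Big(\sum_i c_i\gamma_i+s\kappa\gamma_0\Big)\Phi=0 .
\]
The square of this matrix is $(\frac12\sum c_i^2+s^2\kappa)I$, so $\Phi=0$. Thus $\cU'=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:double}]
Since $3\le n+2$, Theorem~\ref{t:structure} applies. If all three pairs of regions are adjacent, the double bubble is standard. Otherwise $\Sigma^2$ is empty and there are exactly two walls, each lying in a sphere.

Each wall is open and closed in its sphere minus $\Sigma^s$. That set is connected, because $\Sigma^s$ is $\cH^{n-2}$-null. So $\Sigma$ is the union of two whole spheres, and these are round because $\Sigma$ is compact. They can meet only in $\Sigma^s$, so they do not cross. Hence they are disjoint or tangent.
\end{proof}

\end{document}
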